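# Positive scalar curvature in families of unoriented manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a parametrised Gromov–Lawson theorem with no restriction on the dimension of the base. For each $d\geq 2$, every map from a finite complex to the looped classifying space of the unoriented cobordism category lifts to the positive scalar curvature (psc) cobordism category. For a set of dimensions of density one, this determines the action of diffeomorphisms on psc metrics, in families over finite complexes, for manifolds of tangential 2-type $BO(d)$: it is trivial.

The proof splits the Madsen–Tillmann spectrum into two parts. One is generated by bundles of real projective spaces. The other is a stage of the symmetric power filtration of $H\mathbb F_2$, and Kuhn's solution of the Whitehead conjecture shows that sphere bundles account for all of its homotopy in non-negative degrees.

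## 1. Introduction

Let $W$ be a compact $d$-manifold and $g$ a psc metric on $\partial W$. Write $\mathcal R^+(W)_g$ for the space of psc metrics on $W$ which equal $dx^2+g$ near the boundary. A smooth bundle $E\to X$ with fibre $W$ and trivialised boundary has an associated bundle
$$\mathcal R^+(E/X)_g\longrightarrow X$$
with fibre $\mathcal R^+(W)_g$. Its sections are the fibrewise psc metrics on $E$.

Ebert and Randal-Williams [ERW2, Theorem E] proved that if $d\geq6$ and $(W,\partial W)$ is 2-connected, then this bundle is pulled back from a fibration over $\Omega^\infty \mathrm{MT}\theta$, where $\theta$ is the tangential 2-type of $W$. In the spin case the family index shows that the fibration is non-trivial. Without a spin structure no obstruction is in sight, and one expects every bundle to carry a fibrewise psc metric. We prove this for the 2-type $BO(d)$.

Put $r=\lfloor d/2\rfloor$. Call $d$ *good* if $r\geq 6$ and either

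- $d$ is odd and none of $r,r-1,r-2$ is a power of $2$, or
- $d$ is even and none of $r,r-1,r-2$ is a prime power.

The good dimensions have density one, and the smallest is $15$.

**Theorem A.** *Let $d$ be good. Assume that the inclusion $\partial W\to W$ and the Gauss map $W\to BO(d)$ are 2-connected, and let $g\in\mathcal R^+(\partial W)$. Let $E\to X$ be any smooth $W$-bundle with trivialised boundary over a connected finite complex. Then $\mathcal R^+(E/X)_g$ is weakly equivalent over $X$ to $X\times\mathcal R^+(W)_g$.*

*In particular, every element of $\mathcal R^+(W)_g$, regarded as a metric on one fibre, extends to a fibrewise psc metric on $E$.*

The condition on the Gauss map says that $W$ is non-orientable, $\pi_1(W)=\mathbb Z/2$, and the universal cover is not spin. One obtains examples by removing a thickened 2-skeleton from any closed manifold with these properties. Taking $X$ to be a sphere shows that the orbit maps $\mathrm{Diff}_\partial(W)\to\mathcal R^+(W)_g$ vanish on all homotopy groups.

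### 1.1. The psc cobordism category

Theorem A comes from a statement which holds in every dimension. Let $\mathcal C_d$ be the cobordism category of unoriented $d$-manifolds and $\mathcal P_d$ its psc version. Let $\mathcal P_d^{2,\mathrm{rst}}\subset\mathcal P_d$ be the subcategory of right stable psc cobordisms which are 2-connected relative to their outgoing boundary. Loops are based at the empty manifold.

**Theorem B.** *Let $d\geq2$ and let $X$ be a finite complex. Every map $X\to\Omega B\mathcal C_d$ lifts up to homotopy to $\Omega B\mathcal P_d$. If $d$ is good, it lifts to $\Omega B\mathcal P_d^{2,\mathrm{rst}}$.*

For $X$ a point, this refines the fact that unoriented bordism is generated by psc manifolds in positive degrees. For general $X$, it says that the parametrised Pontrjagin–Thom class of an unoriented manifold bundle carries no obstruction to fibrewise psc.

### 1.2. Other fundamental groups

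For a CW complex $K$, let $\theta_K:BO(d)\times K\to BO(d)$ be the projection. Then $\mathrm{MT}\theta_K=K_+\wedge\mathrm{MTO}(d)$. Applying the mod 2 Thom class, a map $X\to\Omega B\mathcal C_{\theta_K}$ has a *fundamental class* in
$$\prod_{i\geq0}H^i\bigl(X;H_{d+i}(K;\mathbb F_2)\bigr).$$

**Theorem C.** *Let $d\geq2$ and let $X$ be a finite complex with $\dim X<2^{d+1}-d-2$. Every map $X\to\Omega B\mathcal C_{\theta_K}$ with vanishing fundamental class lifts up to homotopy to $\Omega B\mathcal P_{\theta_K}$. If $d$ is good, it lifts to $\Omega B\mathcal P^{2,\mathrm{rst}}_{\theta_K}$.*

*For $d$ good and such $X$, Theorem A also holds when $W$ has tangential 2-type $\theta_{B\pi}$ and $H_j(\pi;\mathbb F_2)=0$ for all $j>d$.*

### 1.3. Earlier work

When the base is a point, the existence problem was solved for simply connected manifolds by Gromov–Lawson [GL] and Stolz [St], and for the 2-type $BO$ by Rosenberg–Stolz [RS]. Führing [Fü] studied the generation of bordism groups by bundles of projective planes. Frenck [Fr] treated bundles over the circle, by showing that the action of a mapping class depends only on the bordism class of its mapping torus.

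The positive results over higher-dimensional bases that we know of, such as [ERW2, Theorem F] and [Li], are rational in nature. They give finiteness of an orbit map, or a fibrewise psc metric on a multiple of a bundle. The results above are integral, and Theorems A and B hold in all degrees.

On the homotopical side, Kashiwabara and Zare [KZ] split the spectrum $\Sigma^{-d}D(d)$ of Mitchell–Priddy [MP] off $\mathrm{MTO}(d)$, and identified the complement for $d=2$. Our use of the Whitehead conjecture to construct a map $\mathrm{MTO}(d)\to\Sigma^{-d}D(d)$ follows them. The new homotopical point is that, for every $d$, a complement is generated by bundles of real projective spaces. The formula behind this, Proposition 4.1.1, is a parametrised form of the projective bundle relation of Conner–Floyd [CF].

**Remark 1.3.1.** We do not settle the oriented or spin versions of Theorem B. Our argument uses $\mathbb{RP}^m$ for even $m$ in an essential way. We also prove nothing about the homotopy type of the fibre $\mathcal R^+(W)_g$ itself. We expect that the restriction to good dimensions is unnecessary; it is only used to make certain psc cobordisms right stable.

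### 1.4. Outline of the proof

The classes in $\mathrm{MTO}(d)^0(X)$ which lift form a subgroup. This subgroup contains every class which fibres with psc fibres over a lower-dimensional class (§3).

The space $\mathbb{RP}^m$ has an $O(m)$-action with exactly one fixed point, and its tangent bundle splits off a line away from that point. As a result, every class is congruent, modulo projective bundles, to one whose vertical tangent bundle is a sum of line bundles (§4). The case $m=2$ gives further congruences. In cohomology these are the rank one Steinberg idempotents of $GL_d(\mathbb F_2)$.

After imposing all of these congruences, only the summand $\Sigma^{-d}D(d)$ is left. Kuhn's theorem then shows that every remaining class is that of a virtual $S^d$-bundle (§5). We put these steps together in §6.

## 2. Recollections

Throughout, $X$ is a finite complex, and $F^0(X)=[\Sigma^\infty X_+,F]$ for a spectrum $F$. Cohomology has $\mathbb F_2$-coefficients unless stated otherwise, and $\mathcal A$ is the Steenrod algebra.

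### 2.1. Madsen–Tillmann spectra

Abbreviate $\mathrm{MT}(n)=\mathrm{MTO}(n)=BO(n)^{-\gamma_n}$. Direct sum of vector bundles gives maps
$$\mu:\mathrm{MT}(a)\wedge\mathrm{MT}(b)\to\mathrm{MT}(a+b),$$
and we write $\mu$ for their iterates too. The zero section gives $z:\mathrm{MT}(n)\to\Sigma^\infty BO(n)_+$.

Let $G$ be a compact Lie group and $Y$ a closed $m$-dimensional $G$-manifold. The Pontrjagin–Thom collapse, followed by the Gauss map, gives
$$t_Y:\Sigma^\infty BG_+\longrightarrow (Y_{hG})^{-TY}\longrightarrow\mathrm{MT}(m).$$
By [GMTW, Proposition 3.1] there is a cofibre sequence
$$\mathrm{MT}(n+1)\xrightarrow{\,z\,}\Sigma^\infty BO(n+1)_+\xrightarrow{\,t_{S^n}\,}\mathrm{MT}(n)\longrightarrow\Sigma\mathrm{MT}(n+1).\tag{2.1.1}$$

**Lemma 2.1.2.** *Let $p$ be an odd prime. If $n$ is odd, then $\mathrm{MT}(n)$ is $p$-locally contractible. If $n$ is even, then $t_{S^n}$ is a $p$-local equivalence.*

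*Proof.* For odd $n$, the central element $-1\in O(n)$ reverses orientation. Hence the homology of $BO(n)$ with coefficients in the orientation system is annihilated by $2$. This gives the first claim, and the second follows from (2.1.1). ∎

**Lemma 2.1.3.** *Let $d$ be good and let $p$ be a prime, with $p=2$ if $d$ is odd. There is an even $a$ with $6\leq a\leq d-6$ such that $\mu:\mathrm{MT}(a)\wedge\mathrm{MT}(d-a)\to\mathrm{MT}(d)$ has a section after $p$-completion.*

*Proof.* If $p\leq r$, let $q$ be the largest power of $p$ not exceeding $r$. If $p>r$, let $q=3$. Then $3\leq q\leq r-3$, and $\binom rq$ is prime to $p$ by Lucas' theorem.

Put $a=2q$. The fibre of $BO(a)\times BO(d-a)\to BO(d)$ is a Grassmannian of Euler characteristic $\binom rq$. The Becker–Gottlieb transfer [BG], twisted by $-\gamma_d$ and followed by $\mu$, multiplies mod $p$ cohomology by this number. The composite is therefore a $p$-adic equivalence. ∎

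We identify
$$H^*(\mathrm{MT}(1)^{\wedge n})=U_n\cdot\mathbb F_2[x_1,\dots,x_n]\subset\mathbb F_2(x_1,\dots,x_n),\qquad U_n=(x_1\cdots x_n)^{-1}.$$
Then $\mu^*$ identifies $H^*(\mathrm{MT}(n))$ with the symmetric elements, and $z^*$ is the inclusion of the symmetric polynomials.

### 2.2. Psc cobordism categories

A psc cobordism is *right stable* if gluing it to the incoming boundary of any other cobordism induces a weak equivalence on spaces of psc metrics. We use the following results.

(a) There is an equivalence of infinite loop spaces $\Omega B\mathcal C_\theta\simeq\Omega^\infty\mathrm{MT}\theta$ [GMTW]. In dimensions at least $6$, the subcategory $\mathcal C^2_\theta$ of cobordisms which are 2-connected relative to the outgoing boundary has the same classifying space [GRW, Theorem 3.1].

(b) The forgetful maps from $\Omega B\mathcal P_\theta$ and $\Omega B\mathcal P^{2,\mathrm{rst}}_\theta$ to $\Omega B\mathcal C_\theta$ are infinite loop maps [ERW2, §6.3].

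(c) Right stability is preserved by composition. It is also preserved by deformation through psc metrics, with the boundary metrics allowed to vary [ERW2, Lemmas 2.3.3 and 2.3.4].

(d) *Chernysh's theorem.* Let $C\times\mathbb R^q$ be a tubular neighbourhood of a compact neat submanifold $C$, with $q\geq3$. The psc metrics which equal a fixed psc metric $h_C+g^q_{\mathrm{tor}}$ on $C\times D^q$ form a weakly equivalent subspace. This also holds with compatible boundary conditions [ERW2, Theorem 2.2.3].

(e) Let $d\geq6$, let $(W,M=\partial W)$ be 2-connected, and let $\theta$ be the tangential 2-type of $W$. The universal bundle with fibre $\mathcal R^+(W)_g$ is homotopy pulled back along
$$B\mathrm{Diff}_\partial(W)\xrightarrow{\alpha_W}\Omega_{\emptyset,M}B\mathcal C^2_\theta\xrightarrow{\ \sigma\ }\operatorname{hofib}_M\bigl(B\mathcal P_\theta^{2,\mathrm{rst}}\to B\mathcal C_\theta^2\bigr),$$
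where $\sigma(\gamma)=(\emptyset,\gamma)$. This is [ERW2, Theorem 7.1.1], together with the diagram (7.2.1) in its proof.

**Definition 2.2.1.** Let
$$L(X;K)\subset(K_+\wedge\mathrm{MT}(d))^0(X)$$
be the image of $[X,\Omega B\mathcal P_{\theta_K}]$. For $d\geq 6$, let $L^{\mathrm{st}}(X;K)$ be the image of $[X,\Omega B\mathcal P^{2,\mathrm{rst}}_{\theta_K}]$. Both are subgroups. We omit $K$ when it is a point.

### 2.3. Steinberg idempotents and symmetric powers

The group $GL_n(\mathbb F_2)$ acts on $\mathbb F_2(x_1,\dots,x_n)$ by linear substitutions. Let $s_i$ interchange $x_i$ and $x_{i+1}$, and let $b_i$ substitute $x_i+x_{i+1}$ for $x_i$. The $b_i$ generate a Borel subgroup $B_n$. Put
$$e_i=(1+s_i)(1+b_i),\qquad \mathrm{St}_n=\Bigl(\sum_{w\in\Sigma_n}w\Bigr)\Bigl(\sum_{b\in B_n}b\Bigr).$$

**Theorem 2.3.1** (Kuhn [K2])**.** *The $e_i$ are idempotents. If $s_{i_1}\cdots s_{i_N}$ is a reduced word for the longest element of $\Sigma_n$, then $e_{i_1}\cdots e_{i_N}=\mathrm{St}_n$.*

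Such a word may be chosen to begin with any given $s_i$. So in any module, the image of $\mathrm{St}_n$ is the common fixed space of the $e_i$.

**Theorem 2.3.2** (Mitchell–Priddy [MP])**.**

(i) *The image of $\mathrm{St}_n$ on $\mathbb F_2[x_1,\dots,x_n]$ has as a basis the classes $\mathrm{Sq}^IU_n$ with $I$ admissible of length $n$. It is the cohomology of a summand $M(n)$ of the 2-local spectrum $\Sigma^\infty B(\mathbb Z/2)^n_+$.*

(ii) *There is a sequence of 2-local spectra $D(0)\to D(1)\to\cdots\to H\mathbb F_2$ with $D(n)/D(n-1)\simeq\Sigma^nM(n)$ and $D(1)\simeq\Sigma\mathrm{MT}(1)$. The module $H^*(D(n))$ is the quotient of $\mathcal A$ with basis the admissible monomials of length at most $n$.*

The spectra $D(n)$ and $M(n+1)$ have finite homotopy groups for $n\geq1$, so they are 2-complete. The next result is the mod 2 Whitehead conjecture, in its space-level form.

**Theorem 2.3.3** (Kuhn [K1]; see also [KZ])**.** *For $n\geq1$, every map from a suspension spectrum to $\Sigma^{-n}D(n)$ lifts along the connecting map $\partial:M(n+1)\to\Sigma^{-n}D(n)$.*

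## 3. Classes which lift

### 3.1. Bundles with psc fibres

Let $Y$ be a closed $m$-dimensional $G$-manifold with an invariant psc metric $g_Y$, and let $n=d-m\geq0$. Define
$$T_Y=\mu\circ(t_Y\wedge\mathrm{id}):\Sigma^\infty BG_+\wedge\mathrm{MT}(n)\longrightarrow\mathrm{MT}(d).$$

Let $Z$ be an $n$-dimensional cobordism with a metric $g_Z$ and a principal $G$-bundle $Q$ with connection, all cylindrical near the boundary. Then $E=Q\times_GY$ carries submersion metrics $h_t$ with totally geodesic fibres $(Y,t^2g_Y)$. O'Neill's formula reads
$$\mathrm{scal}(h_t)=t^{-2}\mathrm{scal}(g_Y)+\mathrm{scal}(g_Z)-t^2|A|^2.\tag{3.1.1}$$
So $h_t$ is psc for small $t$, and once it is psc it remains so as $t$ decreases.

**Lemma 3.1.2.** *Suppose that $n\geq6$ and that $Z$ is 2-connected relative to its outgoing boundary. Then every psc metric of the form $h_t$ is right stable.*

*Proof.* The space of pairs consisting of a metric $g_Z$ and a connection is convex. By (3.1.1), all the psc metrics in question therefore lie in one path component of $\mathcal R^+(E)$. By (c), it suffices to find one of them which is right stable.

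By Wall's theorem [W], $Z$ is built from its incoming boundary using handles $D^k\times D^q$ with $q\geq3$. Using (c) again, we may assume there is a single handle. Trivialise $Q$ over it, and take the connection to be trivial there. Then $E$ is the trace of a surgery with core $C=Y\times D^k$, which has codimension $q$.

We now apply the construction of right stable metrics on traces from [ERW1, §3] to this core. Give the tube $C\times D^q$ the metric $t^2g_Y+g_{D^k}+g^q_{\mathrm{tor}}$. The complement of the tube is a collar of the outgoing boundary of $E$, whose other end has a corner along $Y\times S^{k-1}\times S^{q-1}$. Give it the corner-smoothing metric of [ERW1, §2]. That metric is cylindrical away from the corner. Near the corner it is the product of the metric of the corner with a metric on a surface. The resulting psc metric on $E$ is thus of the form $h_t$.

Let $V$ be a cobordism starting at the outgoing boundary of $E$. By the corner-smoothing theorem of [ERW1, §2], gluing on $E$ is a weak equivalence from the psc metrics on $V$ to those psc metrics on $E\cup V$ which are standard on the tube. By (d), these include into all psc metrics on $E\cup V$ with the same boundary values by a weak equivalence. ∎

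**Proposition 3.1.3.** *The image of $K_+\wedge T_Y$ on $(-)^0(X)$ lies in $L(X;K)$. If $n\geq6$, it lies in $L^{\mathrm{st}}(X;K)$.*

*Proof.* The source of $K_+\wedge T_Y$ is $\mathrm{MT}\theta'$ for the projection $\theta':K\times BG\times BO(n)\to BO(n)$. Let $\mathcal C'$ be the version of $\mathcal C_{\theta'}$ in which each manifold $Z$ is also equipped with a metric, a connection, and an embedding of $E=Q\times_GY$ over the height function of $Z$. These are contractible choices, so $B\mathcal C'\simeq B\mathcal C_{\theta'}$.

The assignment $Z\mapsto E$ is a functor $\mathcal C'\to\mathcal C_{\theta_K}$. The Pontrjagin–Thom collapse of $E$ is that of $Z$ followed by the fibrewise collapse for $E\to Z$. Under (a), the functor therefore induces $K_+\wedge T_Y$.

Let $\mathcal C'_t\subset\mathcal C'$ be the subcategory on which $h_t$ is psc. On this subcategory the functor lifts to $\mathcal P_{\theta_K}$. By (3.1.1), each space in the nerve of $\mathcal C'$ is the increasing union, as $t\to0$, of the corresponding open subspaces for $\mathcal C'_t$. Hence any map $X\to\Omega B\mathcal C'$ factors up to homotopy through some $\Omega B\mathcal C'_t$. This proves the first claim.

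If $n\geq6$, run the same argument with $\mathcal C^2_{\theta'}$. The cobordisms $E$ are then 2-connected relative to their outgoing boundary, and they are right stable by Lemma 3.1.2. ∎

### 3.2. Sphere bundles

The case $Y=S^d$ has $n=0$, so the second half of Proposition 3.1.3 does not apply to it. The following substitute will be enough.

**Proposition 3.2.1.** *Let $d\geq9$, and let $G=O(3)\times O(d-2)$ act linearly on $S^d$. Then the image of $t_{S^d}:\Sigma^\infty BG_+\to\mathrm{MT}(d)$ on $(-)^0(X)$ lies in $L^{\mathrm{st}}(X)$.*

*Proof.* Consider the two $G$-equivariant null-bordisms
$$A_1=S^2\times D^{d-2},\qquad A_2=D^3\times S^{d-3}$$
of $S^2\times S^{d-3}$. Give the spheres their unit round metrics and the discs torpedo metrics. Both null-bordisms are 2-connected relative to their boundary, and both are right stable by (d).

Running along $A_1$ and then backwards along $A_2$ defines a map $BG\to\Omega B\mathcal P_d^{2,\mathrm{rst}}$. By (b), it extends to an infinite loop map out of $\Omega^\infty\Sigma^\infty BG_+$.

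Let $\bar A_2$ be the reversed cobordism. In $B\mathcal C_d$, our loop is the difference of the loops given by the closed manifolds
$$A_1\cup\bar A_2=S^d\qquad\text{and}\qquad A_2\cup\bar A_2=S^3\times S^{d-3}.$$
So the image of $t_{S^d}-t_{S^3\times S^{d-3}}$ lies in $L^{\mathrm{st}}(X)$. The map $t_{S^3\times S^{d-3}}$ factors through $T_{S^3}$, and $d-3\geq6$. By Proposition 3.1.3, its image lies in $L^{\mathrm{st}}(X)$ as well. ∎

## 4. A splitting principle

### 4.1. The projective bundle formula

Let $O(m)$ act on $\mathbb{RP}^m=\mathbb P(V\oplus\mathbb R)$, where $V=\mathbb R^m$. The round metric is invariant, and it is psc for $m\geq2$.

**Proposition 4.1.1.** *For $m\geq2$ there is a map $\beta_m:\mathrm{MT}(m)\to\mathrm{MT}(1)\wedge\mathrm{MT}(m-1)$ such that*
$$\mathrm{id}_{\mathrm{MT}(m)}\simeq t_{\mathbb{RP}^m}\circ z+\mu\circ\beta_m.$$
*For $m=2$, its effect in cohomology is*
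$$(\beta_2^*f)(x_1,x_2)=f(x_1,x_1+x_2)+f(x_2,x_1+x_2).$$

*Proof.* Write $G=O(m)$, $P=\mathbb P(V\oplus\mathbb R)$ and $H=\mathbb P(V)$. The complement $P\setminus H$ is a copy of $V$, centred at the fixed point $o$. Collapsing $H$ gives a cofibre sequence of $G$-spectra
$$H^{-TP}\xrightarrow{\ j\ }P^{-TP}\xrightarrow{\ c\ }S^V\wedge S^{-V}=S^0.$$

Let $\tau:S^0\to P^{-TP}$ be the Pontrjagin–Thom collapse. Under Atiyah duality, $\tau$ is dual to the projection $P_+\to S^0$, and $c$ is dual to the inclusion of $o$. Hence $c\tau\simeq\mathrm{id}$, and the sequence splits.

Let $i:S^{-V}\to P^{-TP}$ be the map of Thom spectra induced by the inclusion of $o$. Then $ci$ is the zero section $z:S^{-V}\to S^0$. It follows that $c(i-\tau z)\simeq0$, so there is a map $\beta:S^{-V}\to H^{-TP}$ with
$$i\simeq\tau z+j\beta.\tag{4.1.2}$$

Now take homotopy orbits and compose with the Gauss map $(P_{hG})^{-TP}\to\mathrm{MT}(m)$. Then $i$ becomes the identity and $\tau$ becomes $t_P$. Moreover $H_{hG}=BO(1)\times BO(m-1)$, with tautological bundles $\ell$ and $\ell^\perp$, and
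$$TP|_H\cong\ell\oplus(\ell\otimes\ell^\perp).$$
The pair $(\ell,\ell\otimes\ell^\perp)$ is classified by a self-equivalence of $BO(1)\times BO(m-1)$. This identifies $(H_{hG})^{-TP}$ with $\mathrm{MT}(1)\wedge\mathrm{MT}(m-1)$, and under this identification $j$ becomes $\mu$. The first claim follows.

Let $m=2$, and restrict to the diagonal subgroup $(\mathbb Z/2)^2$, which has three fixed points in $P$. Since the sequence splits, we may write $f=j^*\tilde f$. The localisation formula expresses $\tau^*\tilde f$ as the sum of the restrictions of $\tilde f$ to these three points, regarded as rational functions. The contribution of $o$ is $i^*\tilde f$.

By (4.1.2), $\beta_2^*f$ is therefore the sum of the contributions of the two fixed points in $H$. At these points $(\ell,\ell\otimes\ell^\perp)$ has weights $(x_1,x_1+x_2)$ and $(x_2,x_1+x_2)$. ∎

### 4.2. Congruences

For the rest of §4 and in §5, spectra are completed at $2$. We treat two situations at once:

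- **(P)** $d\geq2$, $\ m_0=d$, and $\Lambda=L(X;K)\otimes\mathbb Z_2$;
- **(S)** $d$ is good, $\ m_0=d-6$, and $\Lambda=L^{\mathrm{st}}(X;K)\otimes\mathbb Z_2$.

Here $K$ is a finite complex, so $\Lambda$ is a submodule of the finitely generated $\mathbb Z_2$-module $(K_+\wedge\mathrm{MT}(d))^0(X)$.

For maps $f,f'$ into $\mathrm{MT}(d)$, write $f\equiv f'$ if $f-f'$ is a finite sum of maps each of which factors through some $T_{\mathbb{RP}^m}$ with $2\leq m\leq m_0$. This relation is preserved by precomposition. It has two further properties.

1. By Proposition 3.1.3, congruent maps induce the same homomorphism to $(K_+\wedge\mathrm{MT}(d))^0(X)/\Lambda$.
2. Congruent maps agree on the Thom class $U_d$. Indeed, the source of $T_{\mathbb{RP}^m}$ has no cohomology in degree $-d$.

Put $N=\mathrm{MT}(1)^{\wedge d}$. For $1\leq i<d$, let $\rho_i:N\to N$ be given by $(\beta_2\mu)^2$ on the factors $i$ and $i+1$, and by the identity on the others.

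**Lemma 4.2.1.**

(i) *There is a map $\beta:\mathrm{MT}(d)\to N$ with $\mu\beta\equiv\mathrm{id}$.*

(ii) *We have $\mu\rho_i\equiv\mu$ and $\rho_i^*=e_i$.*

*Proof.* Consider a smash product of Madsen–Tillmann spectra of total rank $d$, mapping to $\mathrm{MT}(d)$ by $\mu$. Suppose one factor is $\mathrm{MT}(m)$, with $2\leq m\leq m_0$. By Proposition 4.1.1, precomposing with $\mu\beta_m$ on that factor does not change the congruence class.

In situation (P), start from $\mathrm{MT}(d)$ and repeat this step until all factors have rank one. In situation (S), first apply the section given by Lemma 2.1.3. Both resulting factors have rank at most $d-6$, so we can continue in the same way. This proves (i).

The case $m=2$ of the same observation gives $\mu\rho_i\equiv\mu$. Finally, applying the formula for $\beta_2^*$ twice sends $f(x,y)$ to
$$f(x,y)+f(x+y,y)+f(y,x)+f(x+y,x).$$
This is $(1+s)(1+b)f$. ∎

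## 5. The remaining summand

### 5.1. Its cohomology

Let $F_d\subset H^*(N)$ be the common fixed space of $e_1,\dots,e_{d-1}$.

**Lemma 5.1.1.** *For every $d\geq1$ we have $F_d=\mathcal AU_d$. A basis is given by the classes $\mathrm{Sq}^IU_d$ with $I$ admissible of length at most $d$.*

*Proof.* The identity
$$\frac1{(x+y)y}+\frac1{(x+y)x}=\frac1{xy}$$
shows that $U_d\in F_d$. The $e_i$ are induced by maps of spectra, so they are $\mathcal A$-linear on $H^*(N)$. Hence $\mathcal AU_d\subset F_d$.

We prove the rest by induction on $d$. For $d=1$ it follows from $\mathrm{Sq}^k(x^{-1})=x^{k-1}$.

For $d\geq2$, let $\mathrm{res}$ denote the coefficient of $x_d^{-1}$. It is induced by the inclusion of the bottom cell in the last factor of $N$. Thus it is $\mathcal A$-linear, sends $U_d$ to $U_{d-1}$, and commutes with $e_1,\dots,e_{d-2}$. So it maps $F_d$ to $F_{d-1}$. By induction it is onto, and the classes $\mathrm{Sq}^IU_d$ of length at most $d-1$ map to a basis.

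Elements of $F_d$ are symmetric, because $e_i$ has $1+s_i$ as its left factor. So an element of $F_d$ with zero residue is a polynomial. By Theorems 2.3.1 and 2.3.2 (i), the polynomials in $F_d$ have as a basis the $\mathrm{Sq}^IU_d$ of length exactly $d$. ∎

**Proposition 5.1.2.** *There is an idempotent self-map $\varepsilon$ of $\mathrm{MT}(d)$ with the following properties.*

(i) *The map $\varepsilon^*$ is a projection of $H^*(\mathrm{MT}(d))$ onto $\mathcal AU_d$.*

(ii) *The image of $1-\varepsilon$ on $(K_+\wedge\mathrm{MT}(d))^0(X)$ lies in $\Lambda$.*

*Proof.* Let $\omega$ be the composite of the $\rho_i$ along a reduced word for the longest permutation, and put $\varphi=\mu\omega\beta$. By Lemma 4.2.1, $\varphi\equiv\mathrm{id}$.

By Theorem 2.3.1, $\omega^*=\mathrm{St}_d$. Its image is $F_d=\mathcal AU_d$. The congruence $\mu\beta\equiv\mathrm{id}$ gives $\beta^*U_d=U_d$. So $\varphi^*=\beta^*\omega^*\mu^*$ has image $\mathcal AU_d$ and is the identity on that submodule.

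The endomorphism ring of a 2-complete spectrum of finite type is profinite. Hence $\varepsilon=\lim_k\varphi^{k!}$ exists and is idempotent. Since $\varphi^*$ is already idempotent, $\varepsilon^*=\varphi^*$, which proves (i).

The image of $1-\varphi$ lies in $\Lambda$. So does the image of
$$1-\varphi^k=(1-\varphi)(1+\varphi+\dots+\varphi^{k-1}).$$
As $\Lambda$ is closed, (ii) follows. ∎

### 5.2. Its homotopy

Call a map $\pi:\mathrm{MT}(n)\to\Sigma^{-n}D(n)$ an *orientation* if it pulls the generator of $H^*(D(n))$ back to $U_n$.

**Lemma 5.2.1.** *Let $n\geq1$, and let $\pi$ be an orientation of $\mathrm{MT}(n)$.*

(i) *The spectrum $\mathrm{MT}(n+1)$ has an orientation.*

(ii) *The composite*
$$\Sigma^\infty B(\mathbb Z/2)^{n+1}_+\longrightarrow\Sigma^\infty BO(n+1)_+\xrightarrow{\,t_{S^n}\,}\mathrm{MT}(n)\xrightarrow{\ \pi\ }\Sigma^{-n}D(n)$$
*is surjective on $(-)^0(X)$.*

*Proof.* By Theorem 2.3.3, $\pi t_{S^n}$ lifts along $\partial$ to a map $\lambda$. Using (2.1.1), we extend to a map of cofibre sequences
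$$\begin{array}{ccccc}
\Sigma^\infty BO(n+1)_+&\longrightarrow&\mathrm{MT}(n)&\longrightarrow&\Sigma\mathrm{MT}(n+1)\\[2pt]
\big\downarrow{\scriptstyle\lambda}&&\big\downarrow{\scriptstyle\pi}&&\big\downarrow{\scriptstyle\Sigma\pi_+}\\[2pt]
M(n+1)&\xrightarrow{\ \partial\ }&\Sigma^{-n}D(n)&\longrightarrow&\Sigma^{-n}D(n+1).
\end{array}$$
The right-hand square shows that $\pi_+$ is an orientation. This proves (i).

The cohomology of $M(n+1)$ is the span of the admissible monomials of length $n+1$ in $H^*(D(n+1))$. By the next square in the cofibre sequences, $z^*\lambda^*$ sends such a monomial $\mathrm{Sq}^I$ to $\mathrm{Sq}^IU_{n+1}$. By Theorem 2.3.2 (i), the composite
$$M(n+1)\longrightarrow\Sigma^\infty B(\mathbb Z/2)^{n+1}_+\longrightarrow\Sigma^\infty BO(n+1)_+\xrightarrow{\ \lambda\ }M(n+1)$$
is therefore an isomorphism in cohomology, and hence an equivalence. Since $\partial$ is surjective on $(-)^0(X)$ by Theorem 2.3.3, this proves (ii). ∎

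**Corollary 5.2.2.** *There is an orientation $\bar\pi$ of $\mathrm{MT}(d)$ whose kernel on $(K_+\wedge\mathrm{MT}(d))^0(X)$ lies in $\Lambda$.*

*Proof.* The equivalence $\mathrm{MT}(1)\simeq\Sigma^{-1}D(1)$ is an orientation. By Lemma 5.2.1 (i), $\mathrm{MT}(d)$ has an orientation $\pi$.

By Lemma 5.1.1 and Theorem 2.3.2 (ii), $\pi^*$ is an isomorphism onto $\mathcal AU_d$. By Proposition 5.1.2 (i), $\pi$ therefore restricts to an equivalence on the summand $\varepsilon\mathrm{MT}(d)$. It follows that $\bar\pi=\pi\varepsilon$ is an orientation whose kernel is the image of $1-\varepsilon$. Now apply Proposition 5.1.2 (ii). ∎

## 6. Conclusion

### 6.1. The lifting theorems

For finite $K$, the group $(K_+\wedge\mathrm{MT}(d))^0(X)$ is finitely generated. So membership of a subgroup can be tested after completion at each prime.

**Lemma 6.1.1.** *Let $K$ be finite and $p$ odd. After $p$-completion, $L(X;K)$ is all of $(K_+\wedge\mathrm{MT}(d))^0(X)$. If $d$ is good, the same holds for $L^{\mathrm{st}}(X;K)$.*

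*Proof.* If $d$ is odd, the group vanishes after $p$-completion by Lemma 2.1.2.

If $d$ is even, then $T_{S^d}=t_{S^d}$ is a $p$-adic equivalence by the same lemma. Proposition 3.1.3 gives the first claim.

If $d$ is even and good, choose $a$ as in Lemma 2.1.3. By Lemmas 2.1.2 and 2.1.3, the map $T_{S^a}$ has a $p$-adic section. Since $d-a\geq6$, Proposition 3.1.3 gives the second claim. ∎

*Proof of Theorem B.* By Lemma 6.1.1 it remains to treat the prime $2$. We work in situation (P) for the first claim and in situation (S) for the second, with $K$ a point.

Let $x\in\mathrm{MT}(d)^0(X)$. Apply Lemma 5.2.1 (ii) to the orientation $\bar\pi$ of Corollary 5.2.2. This gives a class $y\in(\Sigma^\infty B(\mathbb Z/2)^{d+1}_+)^0(X)$ with
$$\bar\pi(x-t_{S^d}y)=0.$$
Hence $x-t_{S^d}y\in\Lambda$.

It remains to see that $t_{S^d}y\in\Lambda$. In situation (P) this follows from Proposition 3.1.3. In situation (S) it follows from Proposition 3.2.1, because $(\mathbb Z/2)^{d+1}\subset O(3)\times O(d-2)$. ∎

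*Proof of the first part of Theorem C.* The given class $x$ comes from a finite subcomplex of $K$. After enlarging that subcomplex, its fundamental class vanishes there too. So we may assume that $K$ is finite, and by Lemma 6.1.1 we need only treat the prime $2$.

The admissible monomial of least degree among those of length greater than $d$ is $\mathrm{Sq}^{2^d}\cdots\mathrm{Sq}^2\mathrm{Sq}^1$, of degree $2^{d+1}-1$. Hence the fibre of $\Sigma^{-d}D(d)\to\Sigma^{-d}H\mathbb F_2$ has no homotopy below degree $2^{d+1}-d-2$. By the bound on $\dim X$, the map
$$(K_+\wedge\Sigma^{-d}D(d))^0(X)\longrightarrow(K_+\wedge\Sigma^{-d}H\mathbb F_2)^0(X)$$
is injective. It sends $\bar\pi x$ to the fundamental class of $x$. Thus $\bar\pi x=0$, and $x\in\Lambda$ by Corollary 5.2.2. ∎

### 6.2. The action of the diffeomorphism group

*Proof of Theorem A and of the second part of Theorem C.* Let $\theta$ be the tangential 2-type of $W$, and let $f:X\to B\mathrm{Diff}_\partial(W)$ classify $E$. Let $\gamma$ be the value of $\alpha_Wf$ at a point $x_0\in X$. Then $\alpha_Wf$ is homotopic to a concatenation $\ell*\gamma$, where $\ell:X\to\Omega B\mathcal C^2_\theta$ is null-homotopic at $x_0$.

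We claim that $\ell$ lifts to a map $\tilde\ell:X\to\Omega B\mathcal P_\theta^{2,\mathrm{rst}}$. In the setting of Theorem A, this is Theorem B. In the setting of Theorem C, the fundamental class of $\ell$ vanishes. Its component in $H^0$ is zero because $X$ is connected and $\ell$ is trivial at $x_0$. The other components lie in groups which are zero by hypothesis. So the first part of Theorem C applies.

Moving the point $\emptyset$ along $\tilde\ell$ gives a homotopy, in the homotopy fibre of (e), from
$$\sigma\alpha_Wf\simeq(\emptyset,\ell*\gamma)$$
to the constant map $(\emptyset,\gamma)$. By (e), the bundle $\mathcal R^+(E/X)_g$ is thus homotopy pulled back along a constant map. It is therefore weakly equivalent over $X$ to a product.

As $X$ is a CW complex, the bundle has a section through any prescribed path component of the fibre over $x_0$. By homotopy lifting, it has one through any prescribed point of that fibre. ∎
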